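# An infinite-dimensional Banach space in which every Chebyshev set is convex

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bardamov and Skvortsov recently constructed nonconvex Chebyshev sets in Hilbert space. We show that an arbitrarily small, uniformly smooth renorming of $\ell^2$ makes every Chebyshev set convex. More generally, a separable Banach space is reflexive if and only if it can be renormed so that, for every nonconvex closed set, some point has two nearest points in it. In the opposite direction, every infinite-dimensional strictly convex reflexive space contains a nonconvex Chebyshev set. Consequently, the Chebyshev sets of a Banach space are exactly its nonempty closed convex sets if and only if the space is finite-dimensional, smooth and strictly convex.

## 1. Introduction

All spaces are real. A subset $C$ of a Banach space $E$ is a *Chebyshev set* if every $x\in E$ has exactly one nearest point $P_Cx$ in $C$. We write $d_C$ for the distance to $C$.

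Oikonomidis, Laude and Patrinos [16] ask which regularity properties of Moreau envelopes persist for generalized conjugates $g^\Phi(y)=\sup_x\{\Phi(x,y)-g(x)\}$. In finite dimensions they deduce continuous differentiability of $g^\Phi$ from single-valuedness of the generalized proximal map [16, Proposition 5.9]. For $\Phi(x,y)=-\frac12\|x-y\|^2$ and $g$ the indicator function of $C$, that map is $P_C$, and $g^\Phi=-\frac12d_C^2$. Whether uniqueness alone forces regularity in infinite dimensions thus leads to the classical problem of Efimov, Stechkin and Klee [7, 14]:

> In which Banach spaces is every Chebyshev set convex? In which do the Chebyshev sets coincide with the nonempty closed convex sets?

### Previous results

See [2, 9, 12] for surveys.

- In Euclidean space every Chebyshev set is convex (Bunt, Motzkin). A finite-dimensional strictly convex space has this property if and only if it is smooth.
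- In infinite dimensions, convexity theorems require an extra hypothesis on the set, such as weak closedness (Klee [14]), approximative compactness (Efimov and Stechkin [8]), or continuity of $P_C$ (Asplund [1], Vlasov [18]).
- Johnson [11], corrected by Jiang [10], found a nonconvex Chebyshev set in an incomplete inner product space.
- In December 2026, Bardamov and Skvortsov [3] found one in every infinite-dimensional Hilbert space. Their construction relies on orthogonal decompositions and quadratic identities.

To my knowledge, no infinite-dimensional Banach space was known in which all Chebyshev sets are convex. The question also remained open for $\ell^p$ and $L^p$ with $1<p<\infty$, $p\ne2$.

### New results

Call a nonempty closed set a *uniqueness set* if every point has **at most** one nearest point in it. Call a norm a *Motzkin norm* if every uniqueness set is convex. For such a norm every Chebyshev set is convex. A norm is *Kadec–Klee* if weak and norm convergence of sequences agree on its unit sphere.

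**Theorem A.** *For a separable infinite-dimensional Banach space $E$, the following are equivalent.*

1. *$E$ is reflexive.*
2. *$E$ has an equivalent Motzkin norm.*
3. *For every $\varepsilon>0$, there is a Fréchet smooth, Kadec–Klee Motzkin norm within a factor $1+\varepsilon$ of the given norm.*

*For $E=\ell^2$, the norm in (3) can be taken uniformly smooth.*

These spaces have many Chebyshev sets, since every closed strictly convex body in a reflexive space is one. The norms we construct are not strictly convex. The next theorem shows that this is unavoidable.

**Theorem B.** *Every infinite-dimensional, strictly convex, reflexive Banach space $E$ contains a nonconvex Chebyshev set $C$ with convex complement. If $E$ is separable and $\varepsilon>0$, one can arrange that*
$$\{\|x\|<1\}\subset E\setminus C\subset\{\|x\|<1+\varepsilon\}.$$

This covers all infinite-dimensional uniformly convex spaces in their given norms. It also answers the second question above completely.

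**Corollary C.** *The Chebyshev sets of a Banach space are exactly its nonempty closed convex sets if and only if the space is finite-dimensional, smooth and strictly convex.*

Theorems A and B are proved independently in Sections 2 and 3. Section 4 proves Corollary C and returns to generalized conjugates.

## 2. Proof of Theorem A

We add to the unit ball a sequence of short segments with dense directions. Each segment forces the distance to any uniqueness set to be quasiconvex in that direction.

Write $B(x,r)$ and $U(x,r)$ for closed and open balls. A set *has a finite $\eta$-net* if it is covered by finitely many closed balls of radius $\eta$.

### 2.1. Two known tools

Call $x$ a *compactness point* for a nonempty closed set $A$ if every sequence $c_k\in A$ with $\|x-c_k\|\to d_A(x)$ has a convergent subsequence. Such a point has a nearest point in $A$. Equivalently, $x$ is a compactness point if and only if
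$$\text{for every }\eta>0\text{ there is }\delta>0\text{ such that }A\cap B(x,d_A(x)+\delta)\text{ has a finite }\eta\text{-net}.\tag{1}$$
Indeed, (1) makes every minimizing sequence totally bounded, and its failure produces a uniformly separated minimizing sequence.

The first lemma is Lau's theorem [15]. We recall the argument of Borwein and Fitzpatrick [4].

**Lemma 1.** *In a reflexive space with a Kadec–Klee norm, the compactness points for a nonempty closed set $A$ form a dense $G_\delta$ set.*

*Proof.* For fixed $\eta$, condition (1) is open in $x$, so the set is $G_\delta$. It contains $A$. By the Borwein–Preiss principle [5], $d_A$ has a Fréchet subgradient at a dense set of points. Let $p$ be such a subgradient at $x\notin A$, so that $\|p\|\le1$.

Let $(c_k)$ be minimizing. Choose $t_k\in(0,1)$ with $t_k\to0$ and $\|c_k-x\|-d_A(x)=o(t_k)$. From
$$d_A(x+t_k(c_k-x))\le(1-t_k)\|c_k-x\|$$
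we get $\liminf p(x-c_k)\ge d_A(x)$. Every weak subsequential limit of $x-c_k$ therefore has norm $d_A(x)$. Reflexivity and the Kadec–Klee property give a norm-convergent subsequence. ∎

Connectedness results of the following kind go back to Vlasov and Tsar'kov (see [2, 12]). We prove the form we need.

**Lemma 2.** *In a reflexive space with a Kadec–Klee norm, the intersection of a uniqueness set $C$ with any open ball is connected or empty.*

*Proof.* Suppose not. Shrinking the ball slightly, we obtain a closed ball $B_0$ with $C\cap B_0=A_1\cup A_2$, where the $A_i$ are disjoint closed sets that both meet the interior of $B_0$. Put $d_i=d_{A_i}$. Call $B(x,r)$ *admissible* if $d_1(x),d_2(x)<r$. Thus $B_0$ is admissible.

*Claim.* Given an admissible $B(x,r)$, an index $i\in\{1,2\}$ and $\eta>0$, there is an admissible $B(x',r')$ such that
$$\|x'-x\|+r'\le r,\qquad d_1(x')=d_2(x')>r'-\eta,$$
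and $A_i\cap B(x',r')$ has a finite $\eta$-net.

Assume $i=1$. The sets $W_j=\{z:\|z-x\|+d_j(z)<r\}$ are open and contain $x$.

We first find $z\in W_1$ with $d_2(z)<d_1(z)$. If $z=x$ does not work, choose $c\in A_2\cap U(x,r)$. Then $[x,c]\subset W_2$ and $d_2(c)=0<d_1(c)$. The last point of this segment at which $d_1\le d_2$ lies in $W_1$ and differs from $c$. Take $z$ slightly beyond it.

The conditions on $z$ are open. By Lemma 1, we may take $z$ to be a compactness point for $A_1$, with a nearest point $a\in A_1$. For $w\in[z,a]$ we have $d_1(w)=d_1(z)-\|w-z\|$. Hence $w\in W_1$. Also $w$ is a compactness point for $A_1$, because its minimizing sequences are minimizing for $z$.

Since $d_1(a)=0<d_2(a)$, some $x'\in[z,a]$ satisfies $d_1(x')=d_2(x')$. By (1), the choice $r'=d_1(x')+\delta$ with $\delta>0$ small proves the claim.

Apply the claim repeatedly, alternating $i$ and taking $\eta=1/k$ at step $k$. This gives nested admissible balls $B_k=B(x_k,r_k)$ with $\|x_{k+1}-x_k\|\le r_k-r_{k+1}$. Thus $x_k\to x_\infty$, $r_k\to r_\infty$, and
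$$d_1(x_\infty)=d_2(x_\infty)=r_\infty,\qquad B(x_\infty,r_\infty)\subset B_0.$$
In particular $d_C(x_\infty)=r_\infty$.

For each $i$, any sequence $c_k\in A_i\cap B_k$ is totally bounded, so it has a cluster point in $A_i\cap B(x_\infty,r_\infty)$. Hence $x_\infty$ has two nearest points in $C$, a contradiction. ∎

### 2.2. Adding one segment

**Proposition 3.** *Let $E$ be reflexive and $y\in E\setminus\{0\}$. Let $N$ and $\|\cdot\|$ be equivalent Kadec–Klee norms on $E$ with closed unit balls $D$ and $D+[-y,y]$, respectively. Suppose that $\partial D$ contains no nondegenerate segment parallel to $y$.*

*If $C$ is a uniqueness set for $\|\cdot\|$, then its $\|\cdot\|$-distance function $d$ is quasiconvex on every line parallel to $y$.*

*Proof.* For $r>0$,
$$\|w\|\le r\iff N(w-ty)\le r\text{ for some }t\in[-r,r].\tag{2}$$
The same equivalence holds with both norm inequalities strict. For the forward direction, decrease $r$. For the reverse direction, note that $\operatorname{int}(rD)+[-ry,ry]$ is open.

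By the hypothesis on $\partial D$, the convex coercive function $t\mapsto N(w-ty)$ has a unique minimizer $\sigma(w)$. The map $\sigma:E\to\mathbb R$ is locally bounded and has closed graph, so it is continuous.

Suppose the conclusion fails. Then there are $x$ and $t_1<0<t_2$ with
$$d(x)>\max\{d(x+t_1y),d(x+t_2y)\}.$$
This condition is open in $x$. By Lemma 1 for $N$ and Baire's theorem, we may assume that $x+sy$ has an $N$-nearest point in $C$ for every rational $s$. Translate so that $x=0$.

Let $m=\max_{t\in[t_1,t_2]}d(ty)>0$. Let $[\alpha,\beta]\subset(t_1,t_2)$ be a connected component of the set of maximizers, possibly a single point. Put
$$J=[\alpha-m,\beta+m],\qquad f(s)=\inf_{c\in C}N(c-sy).$$
The strict form of (2) gives $f\ge m$ on $J$. We show that $f=m$ on $J$.

Fix $\eta>0$ and consider, with balls taken in $\|\cdot\|$,
$$C_\eta=\bigcup_{t\in[\alpha,\beta]}C\cap U(ty,m+\eta).$$
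Each set in this union is nonempty, and connected by Lemma 2. Two of them intersect whenever their parameters differ by less than $\eta/2$. Hence $C_\eta$ is connected.

Since $[\alpha,\beta]$ is a component, there is $t\in(\alpha-\eta,\alpha)$ with $d(ty)<m$. Choose $c_-\in C$ with $\|c_--ty\|<m$. Then $c_-\in C_\eta$. By the strict form of (2), the interval
$$\{s:N(c_--sy)<m\}$$
contains a point $s\le t+m<\beta+m$. It is disjoint from $J$, so it lies entirely to the left of $J$. It contains $\sigma(c_-)$, and therefore $\sigma(c_-)<\alpha-m$.

Symmetrically, some $c_+\in C_\eta$ has $\sigma(c_+)>\beta+m$. Connectedness gives $\sigma(C_\eta)\supset J$.

Given $s\in J$, choose $c\in C_\eta$ with $\sigma(c)=s$. By (2),
$$f(s)\le N(c-sy)=\min_{t\in\mathbb R}N(c-ty)\le m+\eta.$$
Letting $\eta\downarrow0$ proves that $f=m$ on $J$.

Finally, take distinct rationals $s,s'\in(\alpha-m,\alpha+m)$. By the choice of $x$, there are $c,c'\in C$ with
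$$N(c-sy)=N(c'-s'y)=m.$$
By (2), both $c$ and $c'$ are $\|\cdot\|$-nearest points to $\alpha y$. Hence $c=c'$. The convex function $t\mapsto N(c-ty)$ is at least $m$ on $J$, with equality at the interior points $s$ and $s'$. Both are then global minimizers, contradicting the uniqueness of $\sigma(c)$. ∎

### 2.3. The norm

We use a standard renorming theorem [6, Chapter II]. On a separable reflexive space, the locally uniformly rotund (LUR) norms whose dual norms are also LUR form a dense, residual subset of the equivalent norms. LUR norms are strictly convex and Kadec–Klee, and a norm with LUR dual is Fréchet smooth.

*Proof of (1)⇒(3).* By this theorem we may start from an LUR norm $|\cdot|$ with LUR dual norm $|\cdot|_*$. For $\ell^2$, use the usual norm. Let $B$ be its closed unit ball.

Choose linearly independent unit vectors $v_n$ that are dense in the unit sphere. We define $y_n=\delta_nv_n$ inductively. Once $y_1,\dots,y_n$ are chosen, let $\kappa_n>0$ satisfy
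$$\Big|\sum_{k\le n}t_ky_k\Big|\ge\kappa_n\max_{k\le n}|t_k|\qquad(t\in\mathbb R^n).$$
Choose each $\delta_k>0$ so that $\delta_k\le2^{-k}\varepsilon$ and $\delta_k\le2^{-k}\kappa_n/n$ for all $n<k$. Then
$$t\in\ell^\infty,\quad\sum_kt_ky_k=0\quad\Longrightarrow\quad t=0.\tag{3}$$
Indeed, splitting the sum at $n$ gives $\max_{k\le n}|t_k|\le\|t\|_\infty/n$ for every $n$.

The set $Z=\{\sum_kt_ky_k:|t_k|\le1\}$ is compact, convex, symmetric and contained in $\varepsilon B$. **Let $\|\cdot\|$ be the norm with unit ball $B+Z$.** Then $\|x\|\le|x|\le(1+\varepsilon)\|x\|$, and the dual norm is
$$\|a\|_*=|a|_*+\sum_k|a(y_k)|.\tag{4}$$
(A norm of the form (4) was used by Read [17] on $c_0$ for a different problem.)

*Smoothness.* Suppose $\|a_k\|_*=\|b_k\|_*=1$ and $\|a_k+b_k\|_*\to2$. By (4), $|a_k|_*+|b_k|_*-|a_k+b_k|_*\to0$, and hence
$$\Big|\frac{a_k}{|a_k|_*}+\frac{b_k}{|b_k|_*}\Big|_*\to2.$$
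It follows that $\|\cdot\|_*$ is LUR, and uniformly convex if $|\cdot|_*$ is. Thus $\|\cdot\|$ is Fréchet smooth, and uniformly smooth in the case of $\ell^2$.

*The Kadec–Klee property.* For any compact convex symmetric set $K$, the norm with unit ball $B+K$ is Kadec–Klee. To see this, let $w_k\to w$ weakly on its sphere, and write $w_k=b_k+z_k$ with $b_k\in B$, $z_k\in K$. Every subsequence has a further subsequence along which $z_k\to z\in K$. Along it, $b_k\to b=w-z\in B$ weakly. Since $w$ is not interior to $B+K$, we have $|b|=1$. Hence $b_k\to b$ in norm, and so $w_k\to w$ in norm.

*The Motzkin property.* Fix $n$. Define $Z_n$ like $Z$ but with $t_n=0$, and put $D_n=B+Z_n$. Then
$$B+Z=D_n+[-y_n,y_n],$$
and both balls define Kadec–Klee norms.

Suppose $[w,w+\tau y_n]\subset\partial D_n$. Write its endpoints as $b+z$ and $b'+z'$ with $b,b'\in B$ and $z,z'\in Z_n$. A nonzero functional supporting $D_n$ at the midpoint attains its maximum over $B$ at both $b$ and $b'$. Strict convexity gives $b=b'$. Thus $\tau y_n=z'-z$, and (3) gives $\tau=0$.

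Proposition 3 therefore applies for every $n$. If $C$ is a uniqueness set, then $d_C$ is quasiconvex on all lines in a dense set of directions. By continuity it is quasiconvex on every line. Hence $C=\{d_C\le0\}$ is convex.

*The remaining implications.* The implication (3)⇒(2) is trivial. For (2)⇒(1), suppose $E$ is not reflexive. For any equivalent norm, James's theorem gives a functional $a$ that does not attain its norm. The set $\{x:|a(x)|\ge1\}$ is closed and nonconvex. No point outside it has a nearest point in it, so it is a uniqueness set. ∎

## 3. Proof of Theorem B

Through Section 3.4, $E$ is any separable infinite-dimensional reflexive space. Let $X$ be the closed unit ball of $E^*$, let $S$ be its unit sphere, and put $X_r=\{a\in X:\|a\|\le r\}$. Thus $X_r=\emptyset$ for $r<0$.

**Topological terms on $X$ refer to the weak topology unless stated otherwise.**

**Theorem 4.** *For every $\varepsilon>0$ there is a continuous convex function $g:X\to[0,\varepsilon]$ such that, for every $z\in E$, the set*
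$$G(z)=\operatorname*{argmax}_{a\in X}\{a(z)-g(a)\}$$
*either is contained in $S$ or contains exactly one point of $S$.*

We build $g$ as an increasing limit. At each stage we select one unit vector in every flat piece of the current function that meets $X_r$. We then raise the function so as to cut away the other unit vectors from these pieces, and let $r\uparrow1$.

### 3.1. Faces

Fix a dense sequence $(z_i)_{i\ge1}$ in the unit sphere of $E$. The compact space $X$ is metrized by
$$\rho(a,b)=\sum_i2^{-i}|(a-b)(z_i)|\le2.$$
Let $H_n=\{a\in E^*:a(z_1)=\dots=a(z_n)=0\}$. These subspaces are nonzero, and
$$a,b\in X,\quad a-b\in H_n\quad\Longrightarrow\quad\rho(a,b)\le2^{1-n}.\tag{5}$$

An *affine function* will mean a function $a\mapsto a(z)+c$ with $z\in E$ and $c\in\mathbb R$. Call $g:X\to\mathbb R$ *regular* if it is continuous and convex, and for every $a\in X$ there is an affine function $T_a$, the *tangent* at $a$, with
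$$T_a(b)=g(a)+\lim_{t\downarrow0}\frac{g(a+t(b-a))-g(a)}t\qquad(b\in X).$$
Then $T_a$ is the largest affine minorant of $g$ on $X$ that equals $g$ at $a$.

Define the *face* $F_g(a)=\{b\in X:g(b)=T_a(b)\}$. By convexity,
$$b\in F_g(a)\iff g\Big(\frac{a+b}2\Big)=\frac{g(a)+g(b)}2.\tag{6}$$
This relation is closed and symmetric. When it holds, maximality of tangents gives $T_a\le T_b\le T_a$. Hence **the faces partition $X$ into compact convex sets**, and each face $F$ has a single tangent $T_F$.

We use two more pieces of notation.

- $K_g(r)$ is the union of the faces that meet $X_r$. It is compact by (6).
- $O_n(g)$ is the interior, relative to $X$, of the set of $a$ such that $g$ is constant on $(a+H_n)\cap X$.

The sets $O_n(g)$ increase with $n$. If $a\in O_n(g)$, then $(a+H_n)\cap X\subset F_g(a)$.

### 3.2. Cutting faces

For a regular $g$ and a nonempty compact $L\subset X$, define
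$$\widehat L=\bigcup_{F\text{ a face of }g}\overline{\operatorname{conv}}(F\cap L).$$
Note that $F\cap\widehat L=\overline{\operatorname{conv}}(F\cap L)$ for every face $F$.

**Lemma 5.** *Let $\omega:X\to[0,\infty)$ be continuous with zero set $L$. A point $a\in X$ lies outside $\widehat L$ if and only if there is an affine function $\ell$ with $\ell(a)>g(a)$ and $\ell<g+\omega$ on $X$. In particular, $\widehat L$ is compact.*

*Proof.* Let $F=F_g(a)$. If $\ell<g+\omega$, then $\ell\le T_F$ on $F\cap L$, and hence on its closed convex hull. So $a\in\widehat L$ implies $\ell(a)\le g(a)$.

If $a\notin\widehat L$, separation gives an affine $h$ with $h(a)>0$ and $h<0$ on $F\cap L$. (Take $h=1$ if this set is empty.) The nonnegative continuous function $g+\omega-T_F$ vanishes exactly on $F\cap L$. It therefore has a positive minimum on the compact set $\{h\ge0\}$. Now $\ell=T_F+th$ works for small $t>0$.

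The criterion shows that $X\setminus\widehat L$ is open. ∎

**Lemma 6.** *For every $\eta>0$ there is a regular $\tilde g$ such that:*

1. *$g\le\tilde g\le g+\eta$ and $\{\tilde g=g\}=\widehat L$;*
2. *$F_{\tilde g}(a)=F_g(a)\cap\widehat L$ for $a\in\widehat L$;*
3. *$X\setminus\widehat L\subset\bigcup_nO_n(\tilde g)$.*

*Proof.* The set $\widehat L$ is compact and is unchanged by repeating the operation, so we may assume $L=\widehat L$. Put $\omega=\frac\eta4\rho(\cdot,L)^2$.

For each $k\ge1$, apply Lemma 5 with $\min\{\omega,1/k\}$. By compactness, there are finitely many affine functions $\ell<g+\min\{\omega,1/k\}$ such that the sets $\{\ell>g\}$ cover $\{\omega\ge1/k\}$. After a small uniform perturbation, each $\ell$ depends on just one of the coordinates $a(z_i)$.

List all these functions as $\ell_j$. Let $k(j)$ be the stage at which $\ell_j$ was chosen; each stage occurs finitely often. Choose $\delta_j>0$ with
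$$\ell_j+\delta_j\le g+\min\{\omega,1/k(j)\}.\tag{7}$$

We smooth their supremum by a device familiar from renorming theory [6]. Put
$$\Psi(a,t)=\sum_j\Big(1+\frac{\ell_j(a)-t}{\delta_j}\Big)_+^2,\qquad
\tilde g(a)=\min\{t\ge g(a):\Psi(a,t)\le1\}.$$
The function $\Psi$, with values in $[0,\infty]$, is jointly convex, lower semicontinuous and nonincreasing in $t$. By (7), it vanishes for $t\ge g(a)+\omega(a)$. Hence $\tilde g$ is well defined and convex, and $g\le\tilde g\le g+\omega$.

The constraint $\Psi(a,t)\le1$ forces $t\ge\ell_j(a)$ for every $j$. Thus $\tilde g>g$ off $L$, which proves (1).

If $a\in L$, then $0\le\tilde g-g\le\frac\eta4\rho(\cdot,a)^2$. So $\tilde g$ is continuous at $a$ and has the same tangent $T_a$ as $g$. Since $T_a\le g\le\tilde g$, this gives (2).

Now let $a_0\notin L$. Choose $j_0$, $\gamma>0$ and an open neighborhood $V$ of $a_0$ on which $\ell_{j_0}>g+\gamma$. For $a\in V$ and $t\ge\ell_{j_0}(a)$, all terms of $\Psi$ with $1/k(j)\le\gamma$ vanish by (7). Let $\Psi_0$ be the sum of the finitely many other terms, which include the term $j_0$.

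Then $\tilde g(a)$ is, for $a\in V$, the unique solution $t$ of $\Psi_0(a,t)=1$. We have $\partial_t\Psi_0<0$ wherever $\Psi_0>0$. By the implicit function theorem, $\tilde g$ agrees on $V$ with a $C^1$ function of finitely many coordinates $a(z_i)$. This completes the proof of regularity.

Finally, (5) shows that $(a+H_n)\cap X\subset V$ for large $n$ and all $a$ near $a_0$. Hence $a_0\in O_n(\tilde g)$ for large $n$, which proves (3). ∎

### 3.3. Selecting unit vectors

The selection must not acquire further unit vectors when we take its closure.

**Lemma 7.** *Let $0<r<1$, and let $O_1\subset O_2\subset\cdots$ be open subsets of $X$. Let $M\subset X_r\cap\bigcup_nO_n$ be Borel. There is a map $\tau:M\to S$ such that:*

1. *for each $a\in M$, there is $n$ with $a\in O_n$ and $\tau(a)-a\in H_n$;*
2. *$\overline{\tau(M)}\cap S=\tau(M)$.*

*Proof.* Every Borel subset of a Polish space is the image of a closed subset of $\mathbb N^{\mathbb N}$ under a continuous bijection (Lusin–Souslin [13, Theorem 13.7]). Apply this to each $M\cap(O_n\setminus O_{n-1})$, with $O_0=\emptyset$, in the separable Banach space $E^*$. Prefix the resulting sequences by $n$.

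We obtain a closed set $\Omega$ of sequences $\alpha=(\alpha_0,\alpha_1,\dots)$ of positive integers and a norm-continuous bijection $a_0:\Omega\to M$ with $a_0(\alpha)\in O_{\alpha_0}$.

Fix $r<s_0<s_1<\cdots$ with $s_k\uparrow1$, and put $n_0(\alpha)=\alpha_0$. We construct norm-continuous maps $a_k:\Omega\to X$ and locally constant maps $n_k:\Omega\to\mathbb N$ such that, at every $\alpha\in\Omega$,
$$\|a_k\|<s_k,\qquad\alpha_k\le n_k<n_{k+1},\qquad a_{k+1}-a_k\in H_{n_k},\qquad\max_{i\le n_{k+1}}a_{k+1}(z_i)>s_k.\tag{8}$$

Suppose $a_k$ and $n_k$ are given, and fix $\alpha$. Since $H_{n_k(\alpha)}\ne\{0\}$, it contains a vector $v$ with
$$s_k<\|a_k(\alpha)+v\|<s_{k+1}.$$
Choose $n>\max\{n_k(\alpha),\alpha_{k+1}\}$ such that $(a_k(\alpha)+v)(z_i)>s_k$ for some $i\le n$. The same $v$ and $n$ work on a clopen neighborhood of $\alpha$.

Take a countable subcover by such neighborhoods, and make it a clopen partition by subtracting earlier members. On each piece put $a_{k+1}=a_k+v$ and $n_{k+1}=n$. This completes the induction.

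By (5) and (8), the maps $a_k$ converge uniformly in $\rho$ to a continuous map $a_\infty:\Omega\to X$, and $a_\infty-a_k\in H_{n_k}$ for all $k$. The last inequality in (8) then gives $\|a_\infty\|=1$. Thus $\tau=a_\infty\circ a_0^{-1}$ maps into $S$ and satisfies (1).

For (2), suppose $a_\infty(\alpha^j)\to b\in S$. If $(\alpha_k^j)_j$ were unbounded for some $k$, then along a subsequence
$$\rho\big(a_\infty(\alpha^j),a_k(\alpha^j)\big)\le2^{1-\alpha_k^j}\to0.$$
This would give $b\in X_{s_k}$, which is false. So every coordinate of $(\alpha^j)$ is bounded, and a subsequence converges in $\Omega$. By continuity, $b\in a_\infty(\Omega)=\tau(M)$. ∎

### 3.4. The induction

For $r<1$, call a pair $(g,r)$ *good* if:

- $g$ is regular;
- every face meeting $X_r$ contains exactly one point of $S$;
- $X\setminus K_g(r)\subset\bigcup_nO_n(g)$.

The pair $(0,-1)$ is good.

**Lemma 8.** *Let $(g,r)$ be good, let $\max\{r,0\}<r'<1$, and let $\eta>0$. There is a good pair $(\tilde g,r')$ such that*
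$$g\le\tilde g\le g+\eta,\qquad\tilde g=g\text{ on }K_g(r),\qquad K_g(r)\subset K_{\tilde g}(r').$$

*Proof.* The function $q(a)=\sum_i2^{-i}a(z_i)^2$ is continuous and strictly convex on $X$. For each face $F$ that meets $X_{r'}$ but not $X_r$, take the unique minimizer of $q$ on $F\cap X_{r'}$. Let $M$ be the set of these minimizers.

The set $M$ is Borel. Indeed, it is obtained from $X_{r'}$ by removing $K_g(r)$ and the sets
$$\{a\in X:\ q(b)\le q(a)-1/k\text{ for some }b\in F_g(a)\cap X_{r'}\},\qquad k\ge1,$$
which are compact by (6).

Apply Lemma 7 to $M\subset X_{r'}$ and the sets $O_n(g)$. Then $\tau(a)\in F_g(a)\cap S$ for each $a\in M$. Put
$$L=X_{r'}\cup K_g(r)\cup\overline{\tau(M)}.$$
This is a compact subset of $K_g(r')$, and
$$L\cap S=(K_g(r)\cap S)\cup\tau(M).$$
Since faces are disjoint, every face $F$ meeting $X_{r'}$ contains exactly one point $b_F$ of $L\cap S$. All other faces miss $L$.

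We check that $b_F$ is the only unit vector in $Q=\overline{\operatorname{conv}}(F\cap L)$. Let $b\in Q\cap S$. By reflexivity, there is a unit vector $u\in E$ with $b(u)=1$. The compact convex set $Q'=\{a\in Q:a(u)=1\}$ lies in $S$, and its extreme points are extreme in $Q$. By Milman's theorem they lie in $F\cap L$, so they all equal $b_F$. By the Krein–Milman theorem, $Q'=\{b_F\}$. Hence $b=b_F$.

Now apply Lemma 6 to $L$. The faces of $\tilde g$ that meet $X_{r'}$ are exactly the sets $\overline{\operatorname{conv}}(F\cap L)$ just considered. Each contains exactly one unit vector, and their union is $\widehat L$. Thus $K_{\tilde g}(r')=\widehat L\supset K_g(r)$. The remaining assertions are Lemma 6(1) and 6(3). ∎

*Proof of Theorem 4.* Start from $(g_0,r_0)=(0,-1)$. For $n\ge1$, apply Lemma 8 with $r_n=n/(n+1)$ and $\eta=2^{-n}\varepsilon$ to obtain good pairs $(g_n,r_n)$.

The functions $g_n$ increase uniformly to a continuous convex function $g:X\to[0,\varepsilon]$. The sets $K_n=K_{g_n}(r_n)$ increase, so
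$$g=g_n\quad\text{on }K_n\supset X_{r_n}.\tag{9}$$

Suppose that $G(z)$ contains a point $a$ with $\|a\|<1$. Choose $n$ with $\|a\|<r_n$, and let $T$ be the tangent of $g_n$ at $a$. By (9), $a$ minimizes $b\mapsto g_n(b)-b(z)$ on $X_{r_n}$. Since $a$ is a norm-interior point of this ball, the affine function $b\mapsto T(b)-b(z)$ is constant. Hence $G(z)=\{g=T\}$.

We have $T\le g_n\le g$, and $g=g_n$ on $F_{g_n}(a)\subset K_n$. Therefore $G(z)=F_{g_n}(a)$. This face contains exactly one point of $S$. ∎

### 3.5. The Chebyshev set

*Proof of Theorem B.* First let $E$ be separable, and take $g$ from Theorem 4. We pass from $g$ to a set as in the Hilbert space argument of [3, Proposition 2.1]. Define
$$W(z)=\max_{a\in X}\{a(z)-g(a)\},\qquad C=\{z:W(z)\ge1\}.$$
The function $W$ is convex and $1$-Lipschitz, and $\|z\|-\varepsilon\le W(z)\le\|z\|$. Thus $E\setminus C$ is open and convex and satisfies the required inclusions. It is nonempty and bounded, so $C$ is not convex.

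For every $z$, the set $G(z)\cap S$ is nonempty and convex by Theorem 4. By reflexivity and strict convexity, each of its elements attains its norm at exactly one unit vector of $E$. This vector is the same for all of them. Indeed, if $a,b\in G(z)\cap S$, then $(a+b)/2$ has norm one, and a unit vector at which it equals $1$ works for both $a$ and $b$. Call the common vector $u(z)$.

Let $z\notin C$ and put $\delta=1-W(z)>0$. Evaluating at any $a\in G(z)\cap S$ shows that $z+\delta u(z)\in C$. Conversely, if $w\in C$ and $a\in G(w)\cap S$, then
$$1\le W(w)=a(z)-g(a)+a(w-z)\le W(z)+\|w-z\|.$$
So $\|w-z\|\ge\delta$. Equality forces $a\in G(z)$ and $a(w-z)=\delta$, and hence $w=z+\delta u(z)$. Therefore $C$ is Chebyshev, and $d_C=(1-W)_+$.

For general $E$, choose a separable infinite-dimensional closed subspace $Y\subset E^*$. Let $\pi:E\to E/Y_\perp$ be the quotient map. The quotient has dual $Y$, so it is separable, reflexive and infinite-dimensional. Each coset has a unique element of least norm. Lifting unit vectors in this way shows that the quotient is strictly convex.

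Let $C_0$ be the set just constructed in the quotient, and put $C=\pi^{-1}(C_0)$. Then $d_C=d_{C_0}\circ\pi$. A point $c$ is nearest to $x$ in $C$ exactly when $\pi c=P_{C_0}(\pi x)$ and $c-x$ has least norm in its coset. There is exactly one such $c$. The set $C$ is nonconvex and has convex complement. ∎

## 4. Consequences

*Proof of Corollary C.* Suppose the two classes of sets coincide. Then every closed hyperplane is Chebyshev, so every nonzero functional attains its maximum over the unit ball at exactly one point. Hence $E$ is strictly convex, and it is reflexive by James's theorem. Theorem B forces $\dim E<\infty$.

The classical finite-dimensional theorem recalled in Section 1 now gives smoothness. It also gives the converse, since nonempty closed convex sets in a finite-dimensional strictly convex space are Chebyshev. ∎

The next statement follows from Theorems A and B and the residuality of LUR norms quoted in Section 2.3.

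**Corollary D.** *On a separable infinite-dimensional reflexive space, the norms for which every Chebyshev set is convex form a dense but meagre subset of the equivalent norms.*

Finally, for indicator functions, the validity of the implication in [16] from single-valuedness to differentiability depends on the coupling in infinite dimensions.

**Corollary E.** *Let $\Phi(x,y)=-\frac12\|x-y\|^2$, and let $\iota_C$ be the indicator function of $C$.*

1. *For the norms in Theorem A(3), if $P_C$ is everywhere defined and single-valued, then $P_C$ is continuous and $\iota_C^\Phi$ is $C^1$, with $\nabla\iota_C^\Phi(y)=\nabla_y\Phi(P_Cy,y)$.*
2. *In every infinite-dimensional strictly convex reflexive space, there is a set $C$ for which $P_C$ is everywhere defined and single-valued, but $\iota_C^\Phi$ fails to be Gâteaux differentiable at some point.*

*Proof.* (1) The set $C$ is closed and convex, hence weakly closed. By reflexivity, the Kadec–Klee property and uniqueness, every minimizing sequence for $y$ converges to $P_Cy$. This gives continuity of $P_C$. The continuous convex function $\frac12d_C^2$ lies below the $C^1$ function $\frac12\|\cdot-P_Cy\|^2$ and equals it at $y$. It therefore has the same Fréchet derivative at $y$, and this derivative depends continuously on $y$.

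(2) Take the set from Section 3.5. The convex coercive function $W$ attains its minimum, so $d_C$ attains a positive maximum at some point $y$. But $d_C$ decreases at unit rate from $y$ towards $P_Cy$. Thus $d_C^2$ is not Gâteaux differentiable at $y$. ∎

Two questions remain open here: whether a nonseparable reflexive space can carry a Motzkin norm, and whether every Chebyshev set can be convex in a nonreflexive space.
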